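# Regularity and propagation of singularities for the relativistic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a regularity theory for the relativistic heat equation in every dimension and for all nonnegative integrable data. Solutions satisfy a Li–Yau inequality and a Harnack inequality on light cones. Every solution is smooth outside a closed null set, and its singular set is a union of light rays issuing from the singularities of the datum. This gives a Huygens principle for singularities, and smoothness in the whole interior of the support for a large class of data with convex support. Finally, every solution of mass $M$ is within $C_NMt^{-1/2}$ in $L^1$ of the solution of the heat equation. This proves the Gaussian asymptotics and the rate observed numerically by Carrillo, Caselles and Moll.

## 1. Introduction

The relativistic heat equation of Rosenau [R] and Brenier [B] is
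$$
u_t=\operatorname{div}\frac{u\,\nabla u}{\sqrt{u^2+|\nabla u|^2}}\quad\text{in }(0,\infty)\times\mathbb R^N,\qquad u(0)=u_0\ge 0. \tag{1.1}
$$
Andreu, Caselles and Mazón [ACM1] proved that each nonnegative $u_0\in L^1\cap L^\infty$ has a unique entropy solution $u\in C([0,\infty);L^1)$, and that two such solutions satisfy
$$
\|u(t)-\tilde u(t)\|_1\le \|u_0-\tilde u_0\|_1 . \tag{1.2}
$$
The solution map therefore extends by continuity to all nonnegative $u_0\in L^1$. This is what we mean by *the solution*.

### Previous results

Solutions can have jumps that move at speed one, so the basic question is where a solution is smooth. To my knowledge the best previous results are the following; see [CCCSS1] for a survey.

* The support grows at speed exactly one when the datum satisfies a local positivity condition (Andreu, Caselles, Mazón and Moll [ACMM]; Calvo [Cal]).
* A global bound on $\nabla\log u_0$ is preserved. Solutions converge to those of the heat equation as the speed of light tends to infinity (Caselles [Cas1]).
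* Under additional hypotheses on the datum, $u_t$ is a Radon measure [ACM2, Cas2]. Suitable log-concave data with convex support give solutions that are smooth inside their support [ACM2].
* For $N=1$, Carrillo, Caselles and Moll [CCM] proved smoothness inside the support for data that are positive and locally Lipschitz on an interval. They also observed numerically that solutions converge to a Gaussian at rate $t^{-1/2}$.
* For $N=1$, Calvo, Campos, Caselles, Sánchez and Soler [CCCSS2] treated a class of data with finitely many singular points. They showed that no mass crosses a singularity and that interior singularities eventually disappear.

The last two papers use the inverse distribution function, which is available only in one dimension.

### New results

Throughout, $N\ge1$, $0\le u_0\in L^1(\mathbb R^N)$ and $M=\|u_0\|_1>0$. In the half-space $t>0$ put
$$
P=\{(t,x):\operatorname{dist}(x,\operatorname{supp}u_0)<t\},\qquad 
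\Gamma=\{(t,x):\operatorname{dist}(x,\operatorname{supp}u_0)=t\}.
$$

**Theorem 1 (Li–Yau and Harnack inequalities).**

(a) *For $0<s<t$,*
$$
\|u(t)\|_\infty\le C_NM(t^{-N}+t^{-N/2}),\qquad 
|Du(t)|(\mathbb R^N)\le M\Big(\frac Nt+\sqrt{\frac{2N}t}\Big),
$$
*and $\|u(t)-u(s)\|_1\le 2NM\log(t/s)$. In particular $u\in BV((s,t)\times\mathbb R^N)$.*

(b) *In the sense of measures on $\{t>0\}$,*
$$
\sqrt{u^2+|D_xu|^2}-u-u_t\le \frac Nt\,u .
$$

(c) *A representative of $u$ satisfies, whenever $0<s<t$ and $|x-y|\le t-s$,*
$$
u(s,y)\le u(t,x)\Big(\frac ts\Big)^N\exp\Big((t-s)-\sqrt{(t-s)^2-|x-y|^2}\Big). \tag{1.3}
$$

(d) *$u$ is locally bounded away from zero in $P$ and vanishes a.e. outside $P$.*

The exponent in (1.3) is exactly the relativistic transport cost from which Brenier derived (1.1).

Call a point *regular* if $u$ agrees a.e. near it with a positive $C^\infty$ function. The *singular set* $\Sigma$ is the set of points of $P\cup\Gamma$ that are not regular. It is closed in $\{t>0\}$. By (d), it contains the front $\Gamma$, and $u$ is smooth off $\Sigma$.

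We next record the directions in which the datum is singular. Define $\mathrm{WF}(u_0)\subset \mathbb R^N\times S^{N-1}$ by declaring that $(y,\omega)\notin \mathrm{WF}(u_0)$ if there are a ball $U\ni y$, a constant $K\ge0$ and a vector $\xi$ with $\xi\cdot\omega<1$ such that $u_0\in BV(U)$ and
$$
|Du_0|+\xi\cdot Du_0\le Ku_0\quad\text{as measures in }U. \tag{1.4}
$$
Let $S_0$ be the set of points that have no neighbourhood in which either $u_0=0$ or $\log u_0$ is Lipschitz. Taking $\xi=0$ shows that
$$
\mathrm{WF}(u_0)\subset S_0\times S^{N-1}\subset \operatorname{supp}u_0\times S^{N-1}. \tag{1.5}
$$
For the indicator function of a bounded $C^1$ domain, $\mathrm{WF}(u_0)$ consists of the boundary points with their outer normals.

The main result is the following.

**Theorem 2 (Structure of the singular set).**

(a) *$\Sigma$ has Lebesgue measure zero in $\mathbb R^{N+1}$.*

(b) *For every $(t,x)\in\Sigma$ there is $(y,\omega)\in \mathrm{WF}(u_0)$ such that*
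$$
x=y+t\omega\qquad\text{and}\qquad (s,y+s\omega)\in\Sigma\quad\text{for all }0<s\le t .
$$

Thus singularities are never created at positive times. Each one has travelled from time zero along a straight line at exactly the speed of light.

**Corollary 3.**

(a) *(Huygens principle.) $u$ is smooth near $(t,x)$ unless the sphere $\{y:|y-x|=t\}$ meets $S_0$. In particular, if $\operatorname{supp}u_0\subset \overline{B_R}$, then $u$ is smooth and positive in $\{|x|<t-R\}$, however rough $u_0$ is.*

(b) *(Convex supports.) Let $u_0=e^{f-V}$, where $f:\mathbb R^N\to\mathbb R$ is locally Lipschitz and $V:\mathbb R^N\to(-\infty,\infty]$ is convex. Then $u$ is smooth and positive in all of $P$. This covers every datum that is Lipschitz and bounded away from zero on a convex body and vanishes outside it.*

(c) *(One dimension.) Let $N=1$, and suppose the convex hull of $\operatorname{supp}u_0$ is a bounded interval $[\alpha,\beta]$. If $S_0\cap(\alpha,\beta)$ is compact, then $u$ is smooth and positive in $\{\alpha-t<x<\beta+t,\ t>T\}$ for some finite $T$. If it is empty, one can take $T=0$.*

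Part (b) extends the main regularity theorem of [CCM] to all dimensions. Part (c) extends the eventual smoothing of [CCCSS2] to data that are arbitrary away from the endpoints.

**Theorem 4 (Large times).** *For all $t>0$,*
$$
\|u(t)-e^{t\Delta}u_0\|_1\le C_N\,M\,t^{-1/2}. \tag{1.6}
$$
*Hence $\|u(t)-MG_t\|_1\to0$, where $G_t=(4\pi t)^{-N/2}e^{-|x|^2/4t}$. If $\int|x|u_0<\infty$, the rate is $O(t^{-1/2})$, and this rate is optimal.*

With diffusivity $\kappa$ and speed of light $c$, scaling turns (1.6) into
$$
\|u(t)-e^{\kappa t\Delta}u_0\|_1\le C_NM\frac{\sqrt\kappa}{c\sqrt t}.
$$
So we also obtain a rate for the limit $c\to\infty$ of [Cas1], uniformly over all data of mass $M$.

I do not prove that interior singularities eventually disappear when $N\ge2$, and I do not treat the porous-medium variants of (1.1).

### Method

Put $w=\log u$ and $W=\sqrt{1+|\nabla w|^2}$. The linearized operator, applied to $q=w_t-W$, gives exactly the squared curvature of the graph of $w$. This yields Theorem 1 by the argument of Li and Yau [LY].

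The same identity lets us localize Bernstein's gradient estimate in both position and direction, because $q$ absorbs all the resulting errors. We transport the cutoff along light rays, as in Hörmander's propagation theorem for linear equations [H]. This gives $W\le C(1+q_+)$ away from the rays. That inequality forces the curvature to be large wherever the gradient is large, and large curvature in turn damps the gradient.

Partial regularity comes from combining a.e. differentiability with a small perturbation theorem [S, Wa]. Armstrong, Silvestre and Smart [ASS] use this strategy for elliptic equations.

## 2. Smooth solutions

For $p\in\mathbb R^N$ put
$$
W=\sqrt{1+|p|^2},\qquad \nu=\frac pW,\qquad g=I-\nu\otimes\nu,\qquad a=D_p^2W=\frac gW,\qquad h=W-\frac1W .
$$
Then $0<g\le I$ and $h_p=(1+W^{-2})\nu$. Unless an argument is displayed, these are evaluated at $p=\nabla w$. For $u=e^w$, equation (1.1) reads $u_t=\operatorname{div}(u\nu)$, or equivalently
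$$
w_t=\operatorname{div}\nu+h=a:D^2w+h. \tag{2.1}
$$
Write $\langle x\rangle=\sqrt{1+|x|^2}$. Call a smooth solution of (2.1) *tame* if $w+\langle x\rangle$ and all its derivatives are bounded on each strip $[0,T]\times\mathbb R^N$.

**Lemma 2.1.** *If $w_0+\langle x\rangle$ is smooth and bounded with all its derivatives, then there is a tame solution with $w(0)=w_0$. Moreover, $e^w$ is the entropy solution with datum $e^{w_0}$.*

*Proof.* Let $\Lambda=\|\nabla w_0\|_\infty$. Choose a smooth convex function $\theta(p)$ that vanishes for $|p|\le\Lambda+1$ and equals $|p|^2-\text{const}$ for large $|p|$. Replace $\nu$ in (2.1) by $D_p(W+\theta)$.

The modified equation is uniformly parabolic. The classical theory [LSU, Ch. V, §8], applied to $w-w_0$, together with Schauder estimates, gives a global solution with the required bounds. Each directional derivative of $w$ solves a homogeneous linear parabolic equation without zero-order term. Hence $|\nabla w|\le\Lambda$, and $w$ solves (2.1).

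The function $u=e^w$ is smooth and decays exponentially with all its derivatives. Multiply (1.1) by $T(u)S(u)\varphi$, where $T,S$ are truncations and $\varphi$ is a test function, and integrate by parts. This gives the inequalities that define entropy solutions [ACM1; CCM, Appendix], with equality. ∎

For general $u_0$, let $\eta_k$ be standard mollifiers and put
$$
u_{0,k}=\eta_k*(u_0\mathbf 1_{B_k})+k^{-1}e^{-\langle x\rangle}. \tag{2.2}
$$
Lemma 2.1 gives tame solutions $w_k=\log u_k$. By (1.2), $u_k(t)\to u(t)$ in $L^1$, uniformly in $t$. We pass to a subsequence with $\sum_k\|u_{0,k}-u_0\|_1<\infty$. Then $u_k(t)\to u(t)$ a.e. for every $t$, and we use the representative $u=\liminf_k u_k$.

### The linearized operator

Let $w$ be tame. Define
$$
A=a^{1/2}\,D^2w\;a^{1/2},\qquad H=\operatorname{tr}A=\operatorname{div}\nu,\qquad q=w_t-W=H-\frac1W .
$$
The eigenvalues of $A$ are the principal curvatures of the graph of $w$. With $|A|$ the Hilbert–Schmidt norm,
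$$
|q|\le 1+\sqrt N|A|,\qquad D\nu=aD^2w,\qquad (D\nu)\,g^{1/2}=g^{1/2}A. \tag{2.3}
$$
The linearization of (2.1) is
$$
Lf=f_t-\operatorname{div}(a\nabla f)-h_p\cdot\nabla f .
$$
Its coefficients in nondivergence form are bounded on strips. So the maximum principle holds for smooth functions $f$ that are bounded on $[s,T]\times\mathbb R^N$. We use it in two forms:

* if $Lf\le C$ with $C\ge0$, then $f\le\sup f(s,\cdot)+C(T-s)$;
* if $f(s,\cdot)\le0$ and $Lf\le0$ on $\{f>0\}$, then $f\le0$.

Neither conclusion depends on the size of the coefficients.

**Lemma 2.2.** *We have $L(\partial_iw)=Lw_t=0$ and*
$$
LW=-|A|^2,\qquad Lq=|A|^2. \tag{2.4}
$$
*For every smooth $f$,*
$$
L(Wf)=\mathcal Lf-|A|^2f,\qquad 
\mathcal Lf:=W(f_t-\nu\cdot\nabla f)+q\,\nu\cdot\nabla f-g:D^2f. \tag{2.5}
$$
*For fixed $s$, put $Y=x+(t-s)\nu$. Then, componentwise,*
$$
\mathcal L\nu=|A|^2\nu,\qquad \mathcal LY=\big(q+(t-s)|A|^2\big)\nu. \tag{2.6}
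$$

*Proof.* The first assertion follows by differentiating (2.1). Since $D_p^2W=a$, the chain rule then gives $LW=-\operatorname{tr}(aD^2w\,aD^2w)=-|A|^2$. This proves (2.4).

Since $\nabla W=D^2w\,\nu$, we have $(\nu\cdot\nabla)\nu=a\nabla W$. Differentiating $a=(I-\nu\otimes\nu)/W$ therefore gives
$$
W\operatorname{div}a=-H\nu-2a\nabla W .
$$
Hence
$$
WLf=Wf_t-g:D^2f+H\nu\cdot\nabla f+2a\nabla W\cdot\nabla f-(W+W^{-1})\nu\cdot\nabla f .
$$
Inserting this in $L(Wf)=WLf+fLW-2a\nabla W\cdot\nabla f$ gives (2.5).

Take $f=\nu_i$ in (2.5). Then $Wf=\partial_iw$, so $\mathcal L\nu=|A|^2\nu$. Finally,
$$
\mathcal Lx=(q-W)\nu,\qquad \mathcal L\big((t-s)\nu\big)=W\nu+(t-s)|A|^2\nu .
$$
Adding these two identities completes (2.6). ∎

The absence of $W$ from the right-hand sides of (2.6) is what makes singularities travel along light rays.

## 3. Proof of Theorem 1

**Proposition 3.1.** *Every tame solution satisfies $q\ge-1-N/t$. That is,*
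$$
W-1-w_t\le N/t. \tag{3.1}
$$

*Proof.* Let $F=-q-1$. Where $F>0$ we have $H=q+W^{-1}\le-F$. Hence, at such points,
$$
LF=-|A|^2\le -H^2/N\le-F^2/N .
$$
Choose $\varepsilon>0$ with $F(0,\cdot)\le N/\varepsilon$, and put $f=F-N/(t+\varepsilon)$. On $\{f>0\}$ we have $Lf\le -F^2/N+N/(t+\varepsilon)^2\le0$. Thus $f\le0$. ∎

We first prove (a)–(c) for a tame solution of mass $M$. Statement (b) is (3.1) multiplied by $u$.

For $|v|\le1$, the Cauchy–Schwarz inequality gives $W+v\cdot p\ge\sqrt{1-|v|^2}$. So along a line with velocity $v$,
$$
\frac{dw}{dt}\ge\sqrt{1-|v|^2}-1-\frac Nt .
$$
Integrating from $(s,y)$ to $(t,x)$ gives (1.3).

By (1.3), $u(t,y)\le 2^Ne\,u(2t,x)$ whenever $|x-y|\le\min(t,\sqrt t)$. Integration in $x$ gives the $L^\infty$ bound.

Since $\int u_t=0$, integrating (b) gives
$$
\int u\,(W-1)\,dx\le \frac{NM}t. \tag{3.2}
$$
Now $|\nabla u|=u|p|$ and $|p|\le (W-1)+\sqrt{2(W-1)}$. So (3.2) and Cauchy–Schwarz give the bound on $|Du(t)|$. Also, $u_t\ge-Nu/t$ and $\int u_t=0$ imply $\|u_t\|_1\le 2NM/t$. This proves the last bound in (a).

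All these inequalities pass to the limit along $u_k$. For the gradient terms we use lower semicontinuity of the total variation; in (b), $\sqrt{u^2+|D_xu|^2}$ denotes the variation of the vector measure $(u,D_xu)$. This proves (a)–(c).

For (d), note that tame solutions satisfy
$$
\frac d{dt}\int u\varphi=\int u\,(\varphi_t-\nu\cdot\nabla\varphi),\qquad |\nu|\le1 .
$$
Take $\varphi=\theta(|x-y|\mp t)$, with $\theta$ a nonincreasing approximation of a step function. Passing to the limit, we obtain for every solution
$$
\int_{B_{r+t}(y)}u(t)\ge\int_{B_r(y)}u_0,\qquad \int_{B_r(y)}u(t)\le\int_{B_{r+t}(y)}u_0 .
$$
The second inequality shows that $u=0$ a.e. outside $P\cup\Gamma$. The set $\Gamma$ is null, since it lies on a Lipschitz graph.

If $(t,x)\in P$, choose $y\in\operatorname{supp}u_0$ and $s>0$ with $|x-y|+3s<t$. The first inequality gives $\int_{B_{2s}(y)}u(s)>0$. Averaging (1.3) over this ball bounds $u$ from below near $(t,x)$. ∎

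## 4. Gradient estimates along light rays

In this section $w$ is tame, and
$$
\Theta=\frac{W}{1+q_+}.
$$
Constants depend only on $N$ and on the times, cutoff functions and constant $K$ in the statements. They do not depend on $w$.

**Lemma 4.1.** *Let $\zeta\in C_c^\infty((0,\infty)\times\mathbb R^N)$ with $0\le\zeta\le1$. If $\Theta\le K$ on $\operatorname{supp}\zeta$, then $\zeta^2W\le C$.*

*Proof.* By (2.3), $W+|q|\le C(1+|A|)$ on $\operatorname{supp}\zeta$. Hence (2.5) gives
$$
L(W\zeta^2)\le C\zeta\,(W+|q|)+C-\zeta^2|A|^2\le C\zeta|A|+C-\zeta^2|A|^2\le C .
$$
Apply the maximum principle. ∎

So it suffices to bound $\Theta$. The next lemma transports such bounds.

**Lemma 4.2.**

(a) *Let $0<s<T$ and $\chi\in C_c^\infty(\mathbb R^N\times\mathbb R^N)$. If $\Theta\,\chi(x,\nu)\le K$ at time $s$, then*
$$
\Theta\,\chi\big(x+(t-s)\nu,\ \nu\big)\le C\quad\text{on }[s,T]\times\mathbb R^N .
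$$

(b) *Let $\chi(y,v)=\zeta(y)^2(1+\xi\cdot v)$, where $\xi\in\mathbb R^N$, $\zeta\in C_c^\infty(\mathbb R^N)$ and $0\le\zeta\le1$. If $W\chi(x,\nu)\le K$ at time $0$, then*
$$
\Theta\,\chi(x+t\nu,\ \nu)\le C\quad\text{on }[0,T]\times\mathbb R^N .
$$

*Proof.* Put $\tau=t-s$, with $s=0$ in case (b). Let $Y=x+\tau\nu$ and $\Phi=W\chi(Y,\nu)$. By (2.5), (2.6) and the chain rule for $\mathcal L$,
$$
L\Phi=-(\chi-\nu\cdot\chi_v)|A|^2+(q+\tau|A|^2)\,\nu\cdot\chi_y-\sum_{j=1}^N D^2\chi\big[(\alpha_j,\beta_j),(\alpha_j,\beta_j)\big]. \tag{4.1}
$$
Here $\alpha_j$ and $\beta_j$ are the columns of the matrices
$$
(DY)g^{1/2}=g^{1/2}(I+\tau A)\qquad\text{and}\qquad (D\nu)g^{1/2}=g^{1/2}A .
$$
Since $g\le I$, we have $|\alpha_j|\le1+\tau|A|$ and $|\beta_j|\le|A|$.

(a) By (4.1) and (2.3), $L\Phi\le C_0(1+|A|^2)$. Put $m=1+N/s$. Proposition 3.1 gives $q+m\ge q_+$ at time $s$. With $\Lambda=\max(K,C_0)$, set
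$$
Q=\Phi-\Lambda(1+m+q).
$$
Then $Q\le0$ at time $s$, and $LQ\le C_0$ by (2.4). Therefore
$$
\Phi\le C_0T+\Lambda(1+m+q)\le C(1+q_+).
$$

(b) Now there is no uniform lower bound for $q$ at the initial time, so we use the special form of $\chi$. For $|v|\le1$,
$$
\chi-v\cdot\chi_v=\zeta^2,\qquad \chi_{vv}=0,\qquad |\chi_y|+|\chi_{yv}|\le C\zeta,\qquad|\chi_{yy}|\le C .
$$
Thus (4.1), with $\zeta$ evaluated at $Y$, gives
$$
L\Phi\le-\zeta^2|A|^2+C\zeta|A|(1+t|A|)+C(1+t|A|)^2\le C_1(1+t^2|A|^2).
$$
On the other hand, by (2.3) and (2.4),
$$
L(t^2q)=t^2|A|^2+2tq\ge\tfrac12t^2|A|^2-2N-2T .
$$
So $Q=\Phi-2C_1t^2q$ satisfies $LQ\le C$ and $Q(0,\cdot)\le K$. Hence
$$
\Phi\le C+2C_1t^2q\le C(1+q_+).\qquad∎
$$

## 5. Proof of Theorem 2

We use the following special case of Wang's theorem [Wa, Theorem 1.1], which is the parabolic version of a theorem of Savin [S]. Write $Q_r=(-r^2,0]\times B_r$.

> **Small perturbation theorem.** Let $F(X,p)$ be smooth and elliptic, with $F(0,0)=0$, and uniformly elliptic on $\{\|X\|\le2,\ |p|\le2\}$. There is $\mu>0$, depending only on $N$ and on the ellipticity constants and $C^2$ norm of $F$ on that set, with the following property. If $v_t=F(D^2v,\nabla v)$ and $|v|\le\mu$ in $Q_1$, then $|\nabla v|\le1$ in $Q_{1/2}$.

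Let $w_k$ be the approximating solutions of Section 2, with associated quantities $W_k,\nu_k,\Theta_k$. Define $\mathcal W$ to be the set of $(t,x,\omega)$ with $t>0$ for which there are $k_j\to\infty$ and $(t_j,x_j)\to(t,x)$ such that
$$
\nu_{k_j}(t_j,x_j)\to-\omega,\qquad \Theta_{k_j}(t_j,x_j)\to\infty. \tag{5.1}
$$
Since $W\ge\Theta$, this forces $|\omega|=1$. Let $\Sigma'$ be the projection of $\mathcal W$ to the variables $(t,x)$. We show that $\Sigma'$ has the required ray structure, and then that $\Sigma'=\Sigma$.

**Step 1. A point lies outside $\Sigma'$ if and only if the $W_k$ are uniformly bounded near it.**

If the $W_k$ are bounded, so are the $\Theta_k$. Conversely, suppose the point is not in $\Sigma'$. By compactness of $\{|\nu|\le1\}$, the $\Theta_k$ are uniformly bounded in some neighbourhood of it. Lemma 4.1 then bounds the $W_k$ in a smaller neighbourhood.

**Step 2. Backward propagation.**

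Assume (5.1), and put $y=x-t\omega$ and $\gamma(s)=y+s\omega$. We claim that for each $s\in(0,t)$ there are points $z_j$ with
$$
z_j\to\gamma(s),\qquad \nu_{k_j}(s,z_j)\to-\omega,\qquad\Theta_{k_j}(s,z_j)\to\infty. \tag{5.2}
$$
In particular, $(s,\gamma(s),\omega)\in\mathcal W$.

Suppose not. Then there are a neighbourhood $O$ of $(\gamma(s),-\omega)$ and a constant $K$ such that, for infinitely many $j$,
$$
\Theta_{k_j}(s,z)\le K\quad\text{whenever }(z,\nu_{k_j}(s,z))\in O .
$$
Choose $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi(\gamma(s),-\omega)=1$. For these $j$, apply Lemma 4.2(a) with $T=t+1$, and evaluate at $(t_j,x_j)$. The argument of $\chi$ tends to
$$
(x-(t-s)\omega,\,-\omega)=(\gamma(s),-\omega).
$$
So $\Theta_{k_j}(t_j,x_j)$ stays bounded along these $j$, contradicting (5.1).

**Step 3. The ray starts in $\mathrm{WF}(u_0)$.**

Keep the notation of Step 2, and suppose $(y,\omega)\notin \mathrm{WF}(u_0)$. Take $U,K,\xi$ as in (1.4). Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta(y)=1$.

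The function $p\mapsto|p|+\xi\cdot p$ is convex and positively homogeneous. Therefore (1.4) and (2.2) give, on $\operatorname{supp}\zeta$ and for large $k$,
$$
|\nabla u_{0,k}|+\xi\cdot\nabla u_{0,k}\le (K+1+|\xi|)\,u_{0,k}.
$$
Since $W\le1+|p|$, it follows that
$$
\zeta^2\,W_k\,(1+\xi\cdot\nu_k)\le K+2+|\xi|\quad\text{at time }0 .
$$
Apply Lemma 4.2(b) and evaluate at $(t_j,x_j)$. The factor $\chi$ tends to $\chi(y,-\omega)=1-\xi\cdot\omega>0$. This again contradicts (5.1).

Thus $(y,\omega)\in \mathrm{WF}(u_0)$. By (1.5), we also get $\Sigma'\subset P\cup\Gamma$.

**Step 4. $\Sigma\subset\Sigma'$.**

Take a point of $(P\cup\Gamma)\setminus\Sigma'$. By Step 1, the gradients $\nabla w_k$ are uniformly bounded in a ball around it. In that ball the equations $L(\partial_iw_k)=0$ are uniformly parabolic with uniformly bounded coefficients.

The De Giorgi–Nash and Schauder estimates [LSU], together with (2.1), bound all derivatives of $w_k$ of order at least one in a smaller ball, uniformly in $k$. The smaller ball meets $P$ in a nonempty open set, where $w_k\to\log u\in\mathbb R$ a.e. by Theorem 1. So $w_k$ converges smoothly in the smaller ball, and the point is regular.

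**Step 5. Points of differentiability lie outside $\Sigma'$.**

Let $(t_0,x_0)\in P$. Suppose that $\log u$, possibly after modification on a null set, is differentiable at $(t_0,x_0)$, with value $c$ and spatial gradient $p_0$. For small $r>0$, define on $Q_1$
$$
v_k(t,x)=\frac{w_k\big(t_0+r^2(t+\tfrac18),\,x_0+rx\big)-c}{r}-p_0\cdot x-r\,h(p_0)\,t .
$$
By (2.1), $\partial_tv_k=F_r(D^2v_k,\nabla v_k)$, where
$$
F_r(X,p)=a(p_0+p):X+r\big(h(p_0+p)-h(p_0)\big).
$$
The small perturbation theorem applies to $F_r$ with a constant $\mu$ independent of $r\le1$.

To check that $v_k$ is small, apply (1.3) with time step $\delta=r^2$. For $t$ near $t_0$,
$$
\frac{e^{-C\delta}}{|B_\delta|}\int_{B_\delta(x)}u_k(t-\delta)\ \le\ u_k(t,x)\ \le\ \frac{e^{C\delta}}{|B_\delta|}\int_{B_\delta(x)}u_k(t+\delta),
$$
where $C$ depends only on $N$ and $t_0$. For fixed $r$, the two averages converge uniformly to those of $u$ as $k\to\infty$.

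For $|t-t_0|\le r^2$ and $|x-x_0|\le r$, the averages of $u$ equal
$$
\exp\big(c+p_0\cdot(x-x_0)+o(r)\big).
$$
This holds at every such time, because $u\in C([0,\infty);L^1)$. Hence
$$
\lim_{r\to0}\ \limsup_{k\to\infty}\ \sup_{Q_1}|v_k|=0 .
$$
Fix $r$ so small that $|v_k|\le\mu$ in $Q_1$ for all large $k$. Then $|\nabla w_k|\le|p_0|+1$ in a fixed neighbourhood of $(t_0,x_0)$, for all large $k$. So $(t_0,x_0)\notin\Sigma'$.

Regular points lie in $P$, by Theorem 1(d), and Step 5 applies to them. Together with $\Sigma'\subset P\cup\Gamma$, this gives $\Sigma'\subset\Sigma$. Thus $\Sigma'=\Sigma$, and Steps 2 and 3 prove part (b).

**Step 6. $\Sigma$ is null.**

By Theorem 1, the function $f=t^Ne^tu$ belongs to $BV_{\rm loc}$ and satisfies $f(s,y)\le f(t,x)$ whenever $|x-y|\le t-s$. By the Calderón–Zygmund theorem [AFP, Theorem 3.83], for a.e. $z_0=(t_0,x_0)$ the functions
$$
f_r(z)=\frac{f(z_0+rz)-f(z_0)}r
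$$
converge in $L^1_{\rm loc}$ to a linear function as $r\to0$.

By monotonicity, for each $\delta>0$ the value $f_r(z)$ lies between the averages of $f_r$ over the two balls of radius $\delta/2$ centred at $z\pm(\delta,0)$. Letting $r\to0$ and then $\delta\to0$ shows that the convergence is locally uniform. So $f$ is differentiable at $z_0$.

Hence $\log u$ is differentiable a.e. in $P$. By Step 5, $\Sigma\cap P$ is null. Since $\Gamma$ is null, part (a) follows. ∎

## 6. Proof of Corollary 3, and an example

**(a)** This follows from Theorem 2(b), Theorem 1(d) and (1.5).

**(b)** Let $\Omega$ be the interior of $\{V<\infty\}$, so that $\operatorname{supp}u_0=\overline\Omega$. Let $y\in\overline\Omega$ and $|\omega|=1$. Suppose there is $z\in\Omega$ such that $d_0=z-y$ satisfies $d_0\cdot\omega>0$. We show that $(y,\omega)\notin \mathrm{WF}(u_0)$.

The function $V$ is bounded above near $z$ and bounded below near $y$. By convexity of $V$ and the Lipschitz bound on $f$, there are $\rho,K>0$ such that
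$$
u_0(x+sd)\ge e^{-Ks}u_0(x)\qquad\text{for }x\in B_\rho(y),\quad |d-d_0|\le\rho,\quad 0\le s\le1 .
$$
Thus $d\cdot Du_0\ge-Ku_0$ as distributions in $B_\rho(y)$, for all these $d$. They span $\mathbb R^N$, so $Du_0$ is a Radon measure there. Optimizing over a countable dense set of such $d$ gives
$$
\rho|Du_0|-d_0\cdot Du_0\le Ku_0 .
$$
This is (1.4) on a smaller ball, with $\xi=-d_0/\rho$, and $\xi\cdot\omega<0$.

Consequently, $(y,\omega)\in \mathrm{WF}(u_0)$ implies that $y\in\overline\Omega$ and $(z-y)\cdot\omega\le0$ for all $z\in\Omega$. Then $\operatorname{dist}(y+t\omega,\Omega)=t$. By Theorem 2(b), $\Sigma\subset\Gamma$.

**(c)** As in [CCCSS2], the mechanism is that no mass crosses a singular ray. Let $(t,x)\in\Sigma$ with $\alpha-t<x<\beta+t$, and choose a sequence as in (5.1). After a reflection we may assume $\omega=1$, so the ray is $\gamma(s)=y+s$ with $y\in S_0$. Put
$$
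m_k(s,\varepsilon)=\int_{-\infty}^{\gamma(s)-\varepsilon}u_k(s,z)\,dz,\qquad J_k=u_k(1+\nu_k)\ge0,
$$
and define $m$ likewise from $u$. Then $\partial_sm_k(s,\varepsilon)=J_k(s,\gamma(s)-\varepsilon)$.

Fix $s_0\in(0,t)$. For times $s\ge s_0$ the $J_k$ are uniformly bounded by Theorem 1(a). By (3.1),
$$
\partial_xJ_k=u_k(\partial_xw_k+\partial_tw_k)\ge-(1+N/s)\,u_k\ge-C .
$$
For each $s\in[s_0,t)$, (5.2) gives points $z_j\to\gamma(s)$ with $J_{k_j}(s,z_j)\to0$. Hence, for $\varepsilon>0$,
$$
\limsup_j J_{k_j}(s,\gamma(s)-\varepsilon)\le C\varepsilon .
$$
Integrating in $s$ and using Fatou's lemma, we get $0\le m(t,\varepsilon)-m(s_0,\varepsilon)\le Ct\varepsilon$. Let $\varepsilon\to0$ and then $s_0\to0$. This gives
$$
\int_{-\infty}^xu(t)=\int_{-\infty}^yu_0,\qquad\text{and so}\qquad \int_x^{\beta+t}u(t)=\int_y^\beta u_0 .
$$
The first identity excludes $y=\alpha$, because $u(t)>0$ on $(\alpha-t,\alpha+t)$. Also $y\ne\beta$, because $x<\beta+t$. Thus $y\in S_0\cap(\alpha,\beta)$, which settles the case in which this set is empty.

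If the set is compact, then $y\le\beta-\delta$ for a fixed $\delta>0$. The second identity gives
$$
0<\int_{\beta-\delta}^\beta u_0\le(\beta-\alpha)\,C_1M\,(t^{-1}+t^{-1/2}).
$$
This bounds $t$. ∎

**Example: singular rays do occur inside $P$.** Fix $\ell>0$. Let $\phi$ be the nonincreasing function whose completed graph is the $C^1$ curve made of the following pieces, in order:

* a horizontal half-line over $(-\infty,1]$;
* a quarter of a unit circle;
* a vertical segment of length $\ell$ over the point $2$;
* an eighth of a unit circle;
* a half-line of slope $-1$.

Tilt the vertical segment slightly and smooth the junctions. This gives smooth nonincreasing Lipschitz approximations $\phi_k$, constant on $(-\infty,1]$, whose graphs have curvature at most $2$.

For $v=\phi_k(|x|-t)$ we have $v_t=|\nabla v|$. Moreover $0\le|p|-h(p)\le1$ and $|\operatorname{div}\nu(\nabla v)|\le 2+(N-1)$. So $v$ solves (2.1) up to an error of at most $N+2$. Compare $v$ with the tame solution that has the same datum, and pass to the limit using (1.2). For $u_0=e^{\phi(|x|)}$ we obtain
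$$
|\log u(t,x)-\phi(|x|-t)|\le(N+2)\,t\quad\text{a.e.}
$$
This solution is positive everywhere, and it jumps across $|x|=2+t$ for all $t<\ell/(2N+4)$. So interior singular rays can be arbitrarily long.

## 7. Proof of Theorem 4

By approximation, it suffices to prove (1.6) for tame solutions. In this section $C$ depends only on $N$. Since $\nabla u=uW\nu$,
$$
u_t=\Delta u-\operatorname{div}E,\qquad E=u\,(W-1)\,\nu .
$$
Put
$$
I(t)=\int u\,(W-1),\qquad J(t)=\int u\,(W-1)|\nu|^2,\qquad D(t)=\int u\,|A|^2 .
$$
By (3.2), $\|E(t)\|_1\le I(t)\le NM/t$. We also need $\|E(t)\|_1$ to be integrable at infinity.

We have $a\nabla w=W^{-2}\nu=h_p-\nu$. So for $f$ bounded with bounded derivatives, integration by parts gives
$$
\int u\,Lf=\int u\,(f_t-\nu\cdot\nabla f)=\frac d{dt}\int uf .
$$
Taking $f=W$ and using (2.4), we find $I'=-D$. Thus
$$
\int_t^\infty D\le I(t)\le \frac{NM}t. \tag{7.1}
$$

Next, $\nu$ is an eigenvector of $a$ wherever it is nonzero, and $D\nu=a^{1/2}Aa^{-1/2}$. Hence $\nu\cdot\nabla|\nu|^2=2\,\nu\cdot A\nu$. Also $|\nu|^2\le2(W-1)$. Multiply (3.1) by $u|\nu|^2$ and integrate, using $u_t=\operatorname{div}(u\nu)$. We obtain
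$$
J\le-2\int u\;\nu\cdot A\nu+\frac Nt\int u|\nu|^2\le 2\sqrt{2JD}+\frac{2N^2M}{t^2}.
$$
Therefore $J\le8D+4N^2M/t^2$, and (7.1) gives $\int_t^{2t}J\le CM/t$. Since $\|E\|_1\le\sqrt{IJ}$,
$$
\int_t^{2t}\|E\|_1\le\Big(\int_t^{2t}I\Big)^{1/2}\Big(\int_t^{2t}J\Big)^{1/2}\le CMt^{-1/2}.
$$
Summing over dyadic intervals, we conclude that $\int_1^\infty\|E\|_1\le CM$.

For $t\le2$, estimate (1.6) is trivial. For $t\ge2$, Duhamel's formula and $\|\nabla G_t\|_1=Ct^{-1/2}$ give
$$
\|u(t)-e^{(t-1)\Delta}u(1)\|_1\le \frac C{\sqrt t}\int_1^{t/2}\|E(s)\|_1\,ds+C\int_{t/2}^t\frac{M\,ds}{s\sqrt{t-s}}\le \frac{CM}{\sqrt t}.
$$
The difference $u(1)-u_0$ is the divergence of the field $\int_0^1u\nu\,ds$, whose $L^1$ norm is at most $M$. So
$$
\|e^{(t-1)\Delta}(u(1)-u_0)\|_1\le CMt^{-1/2}.
$$
Finally, $\|e^{(t-1)\Delta}u_0-e^{t\Delta}u_0\|_1\le CM/t$. Adding the three estimates proves (1.6).

The convergence statements now follow from
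$$
\|e^{t\Delta}u_0-MG_t\|_1\le\int u_0(y)\,\min\big(2,\,C|y|t^{-1/2}\big)\,dy .
$$
For $y\ne0$, the norm $\|G_t-G_t(\cdot-y)\|_1$ is of exact order $t^{-1/2}$ as $t\to\infty$. So a solution and its translate by $y$ cannot both be within $o(t^{-1/2})$ of $MG_t$. The rate is therefore optimal. ∎

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[ACM1] F. Andreu, V. Caselles, J. M. Mazón, The Cauchy problem for a strongly degenerate quasilinear equation, *J. Eur. Math. Soc.* 7 (2005).

[ACM2] F. Andreu, V. Caselles, J. M. Mazón, Some regularity results on the 'relativistic' heat equation, *J. Differential Equations* 245 (2008).

[ACMM] F. Andreu, V. Caselles, J. M. Mazón, S. Moll, Finite propagation speed for limited flux diffusion equations, *Arch. Ration. Mech. Anal.* 182 (2006).

[ASS] S. Armstrong, L. Silvestre, C. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, *Comm. Pure Appl. Math.* 65 (2012).

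[B] Y. Brenier, Extended Monge–Kantorovich theory, in *Optimal Transportation and Applications*, Lecture Notes in Math. 1813, Springer, 2003.

[Cal] J. Calvo, Analysis of a class of degenerate parabolic equations with saturation mechanisms, arXiv:1312.4034.

[CCCSS1] J. Calvo, J. Campos, V. Caselles, O. Sánchez, J. Soler, Flux-saturated porous media equations and applications, *EMS Surv. Math. Sci.* 2 (2015), 131–218.

[CCCSS2] J. Calvo, J. Campos, V. Caselles, O. Sánchez, J. Soler, Qualitative behaviour for flux-saturated mechanisms: travelling waves, waiting time and smoothing effects, *J. Eur. Math. Soc.* 19 (2017); arXiv:1402.1679.

[CCM] J. A. Carrillo, V. Caselles, S. Moll, On the relativistic heat equation in one space dimension, *Proc. London Math. Soc.* 107 (2013); arXiv:1211.6313.

[Cas1] V. Caselles, Convergence of the 'relativistic' heat equation to the heat equation as $c\to\infty$, *Publ. Mat.* 51 (2007), 121–142.

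[Cas2] V. Caselles, On the entropy conditions for some flux limited diffusion equations, *J. Differential Equations* 250 (2011).

[H] L. Hörmander, On the existence and the regularity of solutions of linear pseudo-differential equations, *Enseign. Math.* 17 (1971).

[LSU] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, American Mathematical Society, 1968.

[LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[R] P. Rosenau, Tempered diffusion: a transport process with propagating fronts and inertial delay, *Phys. Rev. A* 46 (1992).

[S] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007), 557–578.

[Wa] Y. Wang, Small perturbation solutions for parabolic equations, *Indiana Univ. Math. J.* 62 (2013); arXiv:1111.5888.
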